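\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{Log-H\"older continuity of the integrated density of states for random elliptic operators without monotonicity or unique continuation}
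\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study second order elliptic operators in $L^2(\R^d)$, $d\geq1$, with bounded measurable coefficients. The coefficients depend locally and analytically on independent random parameters whose density has bounded variation. We prove that the integrated density of states is log-H\"older continuous, with every exponent below one, away from the eigenvalues of the underlying periodic operator. This gives continuity at all energies for sign-changing single site potentials, random magnetic fields, random metrics and random displacements. H\"older continuity fails in the general class. For arbitrary bounded ergodic coefficients we obtain every exponent below one half, for all coupling constants outside a set of logarithmic capacity zero.
\end{abstract}

\section{Introduction}
The subject of this paper is the density of states of ergodic operators
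\begin{equation}\label{EQ:operator}
 H_\omega=(-i\nabla-a_\omega)\cdot A_\omega(-i\nabla-a_\omega)+V_\omega
\end{equation}
in $L^2(\R^d)$, $d\geq1$. Here $A_\omega$ is a uniformly positive real symmetric matrix, $a_\omega$ is a real vector field and $V_\omega$ is a real function. All three are bounded and measurable. Let $\lambda_j$ be the Dirichlet eigenvalues of $H_\omega$ in the cube $(0,L)^d$. As $L\to\infty$ the measures $L^{-d}\sum_j\delta_{\lambda_j}$ converge almost surely to a deterministic measure $\nu$, whose distribution function is the integrated density of states (IDS). We ask how small
\begin{equation*}
 \nu([E-\eps,E+\eps])
\end{equation*}
is for small $\eps$. For $H_\omega=-\Delta+V_\omega$ and $d\leq3$, Bourgain and Klein \cite{BK} proved that
\begin{equation}\label{EQ:BK}
 \nu([E-\eps,E+\eps])\leq C|\log\eps|^{-\kappa_d},\qquad \kappa_1=1,\quad\kappa_2=\tfrac14,\quad\kappa_3=\tfrac18 .
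\end{equation}
For $d=2,3$ their proof rests on quantitative unique continuation. If $H_\omega$ depends monotonically on random parameters with a density, one can often do much better by means of a Wegner estimate, see \cite{CHK}.

Many natural models fit neither approach. A single site potential that changes sign, a random magnetic field and a randomly displaced atom are all non-monotone perturbations. For measurable $A_\omega$ and $d\geq3$ unique continuation is false \cite{Fi}. To the best of our knowledge it has been open whether the IDS of such models is continuous at all energies, even when the parameters are uniformly distributed. Our aim is to prove that it is, in every dimension and with a rate.

\subsection{The main results}
It is convenient to collect the coefficients in one matrix. Put $Ju=(u,\nabla u)\in\C^{d+1}$. For a bounded measurable field $B$ of $(d+1)\times(d+1)$ matrices let
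\begin{equation*}
 \h_B[u,v]=\int B(x)Ju(x)\cdot\overline{Jv(x)}\,dx .
\end{equation*}
We call $B$ \emph{$m$-elliptic} if $B(x)$ is Hermitian and $m^{-1}\leq B(x)\leq m$ for all $x$. After a large constant is added to $V_\omega$, which only shifts the energy, the form of \eqref{EQ:operator} is of this type.

\begin{assumption}\label{ASS:main}
Let $Q\subset\R^N$ be a compact convex set containing $0$ and let $\Gamma\subset\Z^d$ be finite. The operator $H_\omega$ is associated with the form $\h_{B_\omega}$ on $H^1(\R^d)$, where the following holds.
\begin{enumerate}[label={$\roman*)$}]
\item The variables $\omega_k$, $k\in\Z^d$, are independent and have a common density $\rho\in BV(\R^N)$ supported in $Q$.
\item For $k\in\Z^d$ and $y\in[0,1)^d$ we have
\begin{equation*}
 B_\omega(k+y)=\mathcal B\big(y,(\omega_{k+j})_{j\in\Gamma}\big).
\end{equation*}
The function $\mathcal B(y,s)$ is defined for $s$ in a fixed complex neighbourhood of $Q^\Gamma$. It is bounded, measurable in $y$ and holomorphic in $s$.
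\item There is an $m\geq1$ such that $\mathcal B(\cdot,s)$ is $m$-elliptic for all $s\in Q^\Gamma$.
\end{enumerate}
\end{assumption}

We write $H_0$ for the periodic operator in $L^2(\R^d)$ obtained by setting all $\omega_k=0$. The point $0$ need not belong to the support of $\rho$.

\begin{thm}\label{THM:main}
Let $d\geq1$ and let $H_\omega$ satisfy Assumption~\ref{ASS:main}. Let $K\subset\R$ be a compact set containing no eigenvalue of $H_0$. Then
\begin{equation}\label{EQ:main}
 \nu([E-\eps,E+\eps])\leq C\,\frac{\log|\log\eps|}{|\log\eps|}
\end{equation}
for all $E\in K$ and $\eps\in(0,e^{-2}]$. The constant $C$ depends only on $K$ and the data in Assumption~\ref{ASS:main}.
\end{thm}

\begin{remark}
The eigenvalues of $H_0$ have to be excluded. Indeed, $\mathcal B$ may be independent of $s$, and the IDS of a periodic operator jumps at each eigenvalue. The theorem says that the disorder creates no further jumps.
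\end{remark}

For the standard models no energy is excluded.

\begin{corollary}\label{COR:models}
Let $d\geq1$ and let the $\omega_k$ be as in Assumption~\ref{ASS:main}~$i)$. Then \eqref{EQ:main} holds for every compact $K\subset\R$ in each of the following cases.
\begin{enumerate}[label={$\alph*)$}]
\item $N=1$ and $H_\omega$ is given by \eqref{EQ:operator} with
\begin{equation*}
 A_\omega=I+\sum_k\omega_kS(\cdot-k),\quad a_\omega=\sum_k\omega_kb(\cdot-k),\quad V_\omega=V_0+\sum_k\omega_kw(\cdot-k).
\end{equation*}
Here $S=S^T$, $b$ and $w$ are real, bounded, measurable and compactly supported, $V_0$ is real, bounded and $\Z^d$-periodic, and $A_\omega\geq c>0$ for all $\omega\in Q^{\Z^d}$.
\item $Q=[-r,r]^d$ and $H_\omega=-\Delta+\sum_kw(\cdot-k-\omega_k)$. Here $w$ is real, bounded, measurable and supported in $[r',1-r']^d$ for some $r'>r$.
\end{enumerate}
\end{corollary}

No sign or non-degeneracy condition is imposed on $S$, $b$ or $w$. The next result, a version of Dyson's singularity \cite{Dy}, shows that the modulus of continuity in Theorem~\ref{THM:main} has to be logarithmic.

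\begin{proposition}\label{PRO:Dyson}
There is an operator in $L^2(\R)$ which satisfies Assumption~\ref{ASS:main} with $H_0=1-\Delta$ and for which $\nu([1,1+\eps])\geq c|\log\eps|^{-2}$ for some $c>0$ and all small $\eps$.
\end{proposition}

Hence the best exponent lies between $1$ and $2$. We do not determine it. Our second theorem requires neither independence nor a density. The price is a very small exceptional set of coupling constants.

\begin{thm}\label{THM:ergodic}
Let $d\geq1$ and let $(A_\omega,a_\omega,V_\omega)$ be a jointly measurable $\Z^d$-ergodic field of coefficients as in \eqref{EQ:operator}, with bounds uniform in $\omega$. Let $\nu_t$ be the density of states measure of
\begin{equation}\label{EQ:path}
 (-i\nabla-ta_\omega)\cdot\big((1-t)I+tA_\omega\big)(-i\nabla-ta_\omega)+tV_\omega,\qquad t\in[0,1].
\end{equation}
There is a Borel set $Z\subset[0,1]$ of logarithmic capacity zero with the following property. For all $t\in[0,1]\setminus Z$, $\kappa<\frac12$ and $E_0\in\R$ there is a constant $C$ such that
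\begin{equation*}
 \nu_t([E-\eps,E+\eps])\leq C|\log\eps|^{-\kappa}\qquad\text{for all $E\leq E_0$ and $\eps\in(0,\tfrac12]$.}
\end{equation*}
\end{thm}

The set $Z$ has Hausdorff dimension zero and does not depend on the energy. For $-\Delta+tV_\omega$ the theorem extends to $t\in\R$ by taking a countable union. Bourgain and Klein \cite[Section 1]{BK} observed that a conjectural improvement of quantitative unique continuation would give \eqref{EQ:BK} in all dimensions with any exponent below $\frac12$. Theorem~\ref{THM:ergodic} gives exactly these exponents for $t\notin Z$. It says nothing about a prescribed coupling constant, so it does not solve Simon's problem \cite[Problem 14]{Si} on the continuity of the IDS for every ergodic potential. For measurable $A_\omega$ and $d\geq3$ the set $Z$ can be non-empty, by Filonov's example \cite{Fi}.

\subsection{Previous results and outline of the paper}
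Craig and Simon \cite{CS1,CS2} proved log-H\"older continuity with exponent one for ergodic Schr\"odinger operators on $\R$ and on $\Z^d$. Delyon and Souillard \cite{DS} gave a short proof of continuity on $\Z^d$. For alloy-type potentials on $\R^d$ with a non-negative single site potential, Combes, Hislop and Klopp \cite{CHK} showed that the IDS is as regular as the single site distribution.

Without monotonicity, Wegner estimates are known under restrictions on the energy or on the model. Sign-changing single site potentials were treated in \cite{Kl,HK} at energies outside the unperturbed spectrum, and in \cite{Ve} when they are generalised step functions. Erd\H{o}s and Hasler \cite{EH} treated planar magnetic fields with randomness on arbitrarily small scales. The random displacement model was treated near the bottom of the spectrum in \cite{KLNS}. For random principal coefficients we refer to \cite{LPPV,DV}, where the structure of the perturbation or unique continuation is used. Where these results apply they typically give more than \eqref{EQ:main}. For periodic operators with measurable coefficients, Fu and Huang \cite{FH} recently proved that on a path leading to the Laplacian only countably many operators have eigenvalues. Their argument compares two Bloch fibres and so uses periodicity.

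Several of our tools have predecessors. Subharmonicity in the energy is the basis of \cite{CS1,CS2}. Subharmonicity in the random parameters was used as a substitute for monotonicity by Bourgain \cite{Bo} and Kr\"uger \cite{Kr}, for lattice models at large disorder. Subharmonic functions of the spectrum, with exceptional sets of capacity zero, are classical in Banach algebra theory \cite{Au}. Lemma~\ref{LE:boundary} is related to the spectral shift bounds of \cite{HKNSV}. Its proof imposes linear conditions on a spectral subspace, as in \cite{DS,BK}.

Section~\ref{sec:pre} fixes the notation and recalls some potential theory. In Section~\ref{sec:sums} we prove a Harnack inequality for eigenvalue sums along an analytic path of operators, with a constant independent of the volume. In Section~\ref{sec:aux} we show that a cube of side $|\log\eps|^2$ already resolves an energy window of width $\eps$, and we estimate the periodic operator. Such a cube contains so few random variables that their joint law hardly changes under $\omega\mapsto t\omega$, for $t$ in an interval whose length is a negative power of $|\log\eps|$. Averaging over this interval costs only a factor $\log|\log\eps|$ in the Harnack inequality. This step is carried out in Section~\ref{sec:model}. Sections~\ref{sec:main} and~\ref{sec:ergodic} contain the proofs of the results stated above.

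\section{Preliminaries}\label{sec:pre}
We write $\N=\{1,2,\dots\}$ and $\Lambda_L=(0,L)^d$ for $L\in\N$. When $E$ is understood we put $I_\eps=[E-\eps,E+\eps]$. For an $m$-elliptic $B$ let $\lambda_j(B,L)$ be the eigenvalues of the form $\h_B$ on $H^1_0(\Lambda_L)$, repeated according to multiplicity, and set
\begin{equation*}
 \nu_{B,L}=L^{-d}\sum_j\delta_{\lambda_j(B,L)}.
\end{equation*}
Comparison with $m^{-1}(1-\Delta)$ shows that
\begin{equation}\label{EQ:Weyl}
 \supp\nu_{B,L}\subset[m^{-1},\infty)\qquad\text{and}\qquad\nu_{B,L}((0,E])\leq(mE)^{d/2}\quad\text{for $E>0$}.
\end{equation}
In particular $\lambda^{-q}$ is integrable with respect to $\nu_{B,L}$ for $q>d/2$, with tails that are small uniformly in $L$.

Let $B_\omega$ be a $\Z^d$-ergodic $m$-elliptic field. The Dirichlet counting functions are superadditive under subdivision of boxes. By the superadditive ergodic theorem (see \cite{AK,KM}) the measures $\nu_{B_\omega,L}$ therefore converge vaguely, almost surely, to a deterministic measure $\nu$. Moreover
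\begin{equation}\label{EQ:superadd}
 \nu((0,E])\geq\E\,\nu_{B_\omega,L}((0,E])\qquad\text{for all $L\in\N$ and $E>0$}.
\end{equation}

\subsection{A Harnack inequality for superharmonic functions}
The facts from potential theory that we use can be found in \cite[Chapters 1--5]{Ra}. For a Borel probability measure $\sigma$ on $[0,1]$ put
\begin{equation*}
 M(\sigma)=1+\sup_{z\in\C}\int\log^+\frac1{|t-z|}\,d\sigma(t).
\end{equation*}
If $\sigma$ is the normalised Lebesgue measure on an interval of length $\delta$, then
\begin{equation}\label{EQ:M}
 M(\sigma)\leq1+\frac2\delta\int_0^{\delta/2}\log\frac1s\,ds\leq3+|\log\delta| .
\end{equation}

\begin{lemma}\label{LE:Harnack}
Let $U\subset\C$ be a bounded convex open set containing $[0,1]$. There is a constant $C$, depending only on $U$, such that
\begin{equation*}
 \int\Psi\,d\sigma\leq CM(\sigma)\Psi(0)
\end{equation*}
for every continuous superharmonic $\Psi\geq0$ on $U$ and every $\sigma$ with $M(\sigma)<\infty$.
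\end{lemma}
\begin{proof}
Let $g$ be the Green function of $U$. The Riesz decomposition gives $\Psi=h+\int g(\cdot,z)\,d\tau(z)$, where $h\geq0$ is harmonic and $\tau$ is a positive measure. By Harnack's inequality $h\leq Ch(0)$ on $[0,1]$. It remains to show that
\begin{equation}\label{EQ:Green}
 \int g(t,z)\,d\sigma(t)\leq CM(\sigma)g(0,z)\qquad\text{for all $z\in U$}.
\end{equation}
Fix a connected open set $U'\supset[0,1]$ with closure in $U$. If $z\notin U'$, then $g(\cdot,z)$ is positive and harmonic in $U'$, and \eqref{EQ:Green} follows from Harnack's inequality. If $z\in U'$, then $g(0,z)\geq c>0$ and $g(t,z)\leq\log(\operatorname{diam}(U)/|t-z|)$. These two bounds give \eqref{EQ:Green}.
\end{proof}

\section{Superharmonic eigenvalue sums}\label{sec:sums}
\subsection{Analytic paths of operators}
\begin{definition}
An \emph{$m$-analytic path} is a family of measurable matrix fields $B(t)=B(t,\cdot)$, defined for $t\in\C$ with $\dist(t,[0,1])<m^{-1}$, such that $B(t,x)$ is holomorphic in $t$, has norm at most $m$, and is $m$-elliptic for $t\in[0,1]$.
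\end{definition}

For $\beta\in(0,\frac\pi2)$ let $\Sigma_\beta=\{\lambda\in\C\setminus\{0\}:|\arg\lambda|<\beta\}$. A function is called plurisuperharmonic if its negative is plurisubharmonic.

\begin{proposition}\label{PRO:path}
Let $B(t)$ be an $m$-analytic path, let $l\in\{1,2\}$ and let $\phi\geq0$ be continuous and plurisuperharmonic on $\Sigma_\beta^l$. Then
\begin{equation*}
 \int\Big(\int\phi\,d\nu_{B(t),L}^{\otimes l}\Big)d\sigma(t)\leq CM(\sigma)\int\phi\,d\nu_{B(0),L}^{\otimes l}
\end{equation*}
for all $L\in\N$ and all $\sigma$ with $M(\sigma)<\infty$. The constant $C$ depends only on $m$ and $\beta$.
\end{proposition}
\begin{proof}
By Cauchy's estimate there is a bounded convex open neighbourhood $U$ of $[0,1]$, depending only on $m$ and $\beta$, with the following property. For each $t\in U$ there is a $t_0\in[0,1]$ such that $\norm{B(t,x)-B(t_0,x)}\leq\frac{\sin\beta}{2m}$ for all $x$. Hence
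\begin{equation*}
 \big|\h_{B(t)}[u,u]-\h_{B(t_0)}[u,u]\big|\leq\tfrac12\sin(\beta)\,\h_{B(t_0)}[u,u],
\end{equation*}
and so $\h_{B(t)}[u,u]\in\Sigma_\beta$ for all $t\in U$ and all non-zero $u\in H_0^1(\Lambda_L)$.

Let $e_1,e_2,\dots$ be an orthonormal basis of Dirichlet eigenfunctions for $B(0)$. Denote by $\mu^n_1(t),\dots,\mu^n_n(t)$ the eigenvalues of the matrix $(\h_{B(t)}[e_j,e_i])_{i,j\leq n}$, repeated according to algebraic multiplicity. They belong to the numerical range of this matrix and hence to $\Sigma_\beta$. The function
\begin{equation*}
 \Psi_n(t)=L^{-ld}\sum_{j_1,\dots,j_l\leq n}\phi\big(\mu^n_{j_1}(t),\dots,\mu^n_{j_l}(t)\big)
\end{equation*}
does not depend on the labelling, and it is continuous and non-negative on $U$. Outside a discrete subset of $U$ the eigenvalues can locally be labelled so that they are holomorphic \cite[Section II.1]{Ka}. There $\Psi_n$ is superharmonic. Isolated points are removable for continuous superharmonic functions, so $\Psi_n$ is superharmonic in $U$. At $t=0$ the matrix is diagonal with entries $\lambda_j(B(0),L)$. Lemma~\ref{LE:Harnack} thus gives
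\begin{equation*}
 \int\Psi_n\,d\sigma\leq CM(\sigma)\Psi_n(0)\leq CM(\sigma)\int\phi\,d\nu_{B(0),L}^{\otimes l}.
\end{equation*}
For $t\in[0,1]$ we order the $\mu_j^n(t)$ increasingly. The span of the $e_j$ is dense in $H^1_0(\Lambda_L)$, so the min-max principle shows that $\mu^n_j(t)\to\lambda_j(B(t),L)$ as $n\to\infty$. The claim follows from Fatou's lemma.
\end{proof}

\subsection{A logarithmic kernel}
For $p\in\N$ we take $\beta=\frac{\pi}{4p}$ and define
\begin{equation*}
 G_p(\lambda,\mu)=\log\Big|\frac{\lambda^p+\mu^p}{\lambda^p-\mu^p}\Big|,\qquad\lambda,\mu\in\Sigma_\beta .
\end{equation*}

\begin{lemma}\label{LE:kernel}
For every $T>0$ the function $\min(G_p,T)$ is positive, continuous and plurisuperharmonic on $\Sigma_\beta^2$. For $\lambda,\mu>0$ we have
\begin{equation}\label{EQ:kernel}
 \log\frac{\max(\lambda,\mu)}{p|\lambda-\mu|}\leq G_p(\lambda,\mu)\leq\log\frac{2\max(\lambda,\mu)}{|\lambda-\mu|},
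\end{equation}
and $G_p(\lambda,\mu)\leq4(\mu/\lambda)^p$ if $\lambda\geq2\mu$.
\end{lemma}
\begin{proof}
Since $\re(\lambda/\mu)^p>0$, we have $|\lambda^p+\mu^p|>|\lambda^p-\mu^p|$. Thus $G_p>0$ and $\log|\lambda^p+\mu^p|$ is pluriharmonic, which gives the first statement. For positive arguments put $x=\min(\lambda,\mu)/\max(\lambda,\mu)$, so that $G_p=\log\frac{1+x^p}{1-x^p}$. The bounds follow from $1-x\leq1-x^p\leq p(1-x)$ and $G_p\leq2x^p/(1-x^p)$.
\end{proof}

\section{Auxiliary estimates}\label{sec:aux}
We first estimate the effect of boundary conditions on a narrow energy window. It is essential that the error grows only logarithmically as the window shrinks. Let $n,L\in\N$ and put
\begin{equation*}
 \Omega=\Lambda_{nL},\qquad\mathcal W=\{x\in\R^d: x_i\in L\Z\text{ for some }i\}.
\end{equation*}

\begin{lemma}\label{LE:boundary}
Let $B$ be $m$-elliptic and let $E_0>0$. Let $\mathcal D_1$ and $\mathcal D_2$ be closed subspaces of $H^1(\Omega)$ containing $H^1_0(\Omega\setminus\mathcal W)$, and let $H_i$ be the operator associated with $\h_B$ on $\mathcal D_i$. Then
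\begin{equation*}
 \Tr\boldsymbol1_{I_\eps}(H_1)\leq\Tr\boldsymbol1_{I_{C_0\eps}}(H_2)+C_0\frac{|\log\eps|}{L}|\Omega|
\end{equation*}
for all $|E|\leq E_0$ and $\eps\in(0,\frac12]$. The constant $C_0\geq1$ depends only on $d$, $m$ and $E_0$.
\end{lemma}
\begin{proof}
Put $\ell(x)=\dist(x,\mathcal W)$ and $S_r=\{x\in\Omega:\ell(x)<r\}$ for $r\in\N$. Up to a null set $S_r$ is a union of unit lattice cubes, and $|S_r|\leq2dr|\Omega|/L$. We write $\norm{\cdot}_r$ for the norm in $L^2(S_r)$. Since $\partial\Omega\subset\mathcal W$, multiplication by a Lipschitz function that vanishes on $\mathcal W$ maps $H^1(\Omega)$ into $H_0^1(\Omega\setminus\mathcal W)$.

Let $u$ be in the range of $\boldsymbol1_{I_\eps}(H_1)$ and put $f=(H_1-E)u$. Then $\norm f\leq\eps\norm u$ and
\begin{equation}\label{EQ:weak}
 \h_B[u,v]=E\langle u,v\rangle+\langle f,v\rangle\qquad\text{for all $v\in\mathcal D_1$}.
\end{equation}
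Let $\eta=\min(1,(r+1-\ell)_+)$. The function $\eta^2u=u-(1-\eta^2)u$ belongs to $\mathcal D_1$, and $J(\eta^2u)=\eta^2Ju+2\eta u\,(0,\nabla\eta)$. Using it in \eqref{EQ:weak} we find
\begin{equation*}
 m^{-1}\norm{\eta Ju}^2\leq E_0\norm u_{r+1}^2+\norm f\norm u_{r+1}+2m\norm{\eta Ju}\norm u_{r+1}.
\end{equation*}
Hence, with $C_1$ depending only on $m$ and $E_0$,
\begin{equation}\label{EQ:Cacc}
 \norm{Ju}_r^2\leq C_1\big(\norm u_{r+1}^2+\eps^2\norm u^2\big).
\end{equation}

Fix $q\in\N$ with $C_1(\pi q)^{-2}\leq e^{-2}$ and put $R=\lceil|\log\eps|\rceil+1$. Divide the unit cubes of $S_R$ into cubes of side $1/q$. Let $\mathcal V$ be the space of those $u$ in the range of $\boldsymbol1_{I_\eps}(H_1)$ which have mean zero on each of these small cubes. Then
\begin{equation}\label{EQ:dim}
 \dim\mathcal V\geq\Tr\boldsymbol1_{I_\eps}(H_1)-2dq^dR\,|\Omega|/L .
\end{equation}
For $u\in\mathcal V$ and $r\leq R$, Poincar\'e's inequality on the small cubes and \eqref{EQ:Cacc} give
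\begin{equation*}
 \norm u_r^2\leq(\pi q)^{-2}\norm{\nabla u}_r^2\leq e^{-2}\big(\norm u_{r+1}^2+\eps^2\norm u^2\big).
\end{equation*}
Iterating from $r=2$ to $r=R$, and then using \eqref{EQ:Cacc} once more, we obtain
\begin{equation}\label{EQ:small}
 \norm u_2^2\leq\big(e^{-2(R-1)}+\eps^2\big)\norm u^2\leq2\eps^2\norm u^2,\qquad\norm{Ju}_1^2\leq3C_1\eps^2\norm u^2 .
\end{equation}

Now let $\chi=\min(1,\ell)$. For $u\in\mathcal V$ we have $\chi u\in\mathcal D_2$, and $\norm{\chi u}^2\geq\frac12\norm u^2$ by \eqref{EQ:small}. If $v\in\mathcal D_2$, then $\chi v\in\mathcal D_1$. Since $\nabla\chi$ vanishes almost everywhere outside $S_1$,
\begin{equation*}
 \big|\h_B[\chi u,v]-\h_B[u,\chi v]\big|\leq2m\norm{Ju}_1\norm{Jv}.
\end{equation*}
Together with \eqref{EQ:weak} and \eqref{EQ:small} this yields
\begin{equation*}
 \big|\h_B[\chi u,v]-E\langle\chi u,v\rangle\big|\leq C_2\eps\norm{\chi u}\,\norm{H_2^{1/2}v}\qquad\text{for all $v\in\mathcal D_2$}.
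\end{equation*}
In other words $\norm{(H_2^{1/2}-EH_2^{-1/2})\psi}\leq C_2\eps\norm\psi$ for all $\psi$ in the space $\chi\mathcal V$, which has the same dimension as $\mathcal V$. By the spectral theorem $H_2$ has at least $\dim\mathcal V$ eigenvalues $\lambda$ with $|\lambda-E|\leq C_2\eps\sqrt\lambda$. Such $\lambda$ are bounded in terms of $E_0$ and $C_2$, so they lie in $I_{C_0\eps}$ for a suitable $C_0$. The lemma now follows from \eqref{EQ:dim}.
\end{proof}

The next lemma is the only place where the hypothesis on $H_0$ is used.

\begin{lemma}\label{LE:periodic}
Let $B_0$ be $m$-elliptic and $\Z^d$-periodic, with associated operator $H_0$ in $L^2(\R^d)$. Let $K\subset(0,\infty)$ be a compact set containing no eigenvalue of $H_0$. There is a constant $C$ such that for all $E\in K$, $T\geq1$ and $L\in\N$
\begin{equation}\label{EQ:periodic}
 \int\min\Big(\log^+\frac1{|\lambda-E|},T\Big)\,d\nu_{B_0,L}(\lambda)\leq C\Big(1+\frac{T^2}L\Big).
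\end{equation}
\end{lemma}
\begin{proof}
For $\xi\in\R^d$ let $H_0(\xi)$ be the Bloch operator in $L^2(\R^d/\Z^d)$. Its form is $\h_{B_0}[e^{i\xi\cdot x}u,e^{i\xi\cdot x}v]$, integrated over one cell. Denote its eigenvalues by $\lambda_j(\xi)\geq m^{-1}$ and put
\begin{equation*}
 \nu_{\mathrm{per}}=\frac1{(2\pi)^d}\int_{[0,2\pi]^d}\sum_j\delta_{\lambda_j(\xi)}\,d\xi .
\end{equation*}
We first show that
\begin{equation}\label{EQ:logint}
 \sup_{E\in K}\int\log^+\frac1{|\lambda-E|}\,d\nu_{\mathrm{per}}(\lambda)<\infty .
\end{equation}
We have $H_0(\xi)^{-1}=(1-\Delta)^{-1/2}P(\xi)^{-1}(1-\Delta)^{-1/2}$, where $P$ is a polynomial with bounded operators as coefficients and $P(\xi)$ is invertible for real $\xi$. The operator $(1-\Delta)^{-1/2}$ is in the Schatten class of order $2d$. Hence $H_0(\xi)^{-d}$ is real analytic with values in the trace class, and
\begin{equation*}
 F(\xi,E)=\det\big(1-E^dH_0(\xi)^{-d}\big)=\prod_j\big(1-E^d\lambda_j(\xi)^{-d}\big)
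\end{equation*}
is real analytic on $\R^{d+1}$. If $F(\cdot,E)$ vanished identically, then $E$ would be an eigenvalue of every $H_0(\xi)$ and therefore of their direct integral $H_0$. So this does not happen for $E\in K$.

Fix a point of $[0,2\pi]^d\times K$. By the Weierstrass preparation theorem, after a rotation in $\xi$, the function $F$ is near this point the product of a non-vanishing function and a monic polynomial in $\xi_1$. Since $\int_\R\log^+|\xi_1-z|^{-1}d\xi_1\leq2$ for all $z\in\C$, compactness gives
\begin{equation*}
 \sup_{E\in K}\int_{[0,2\pi]^d}\log^+\frac1{|F(\xi,E)|}\,d\xi<\infty .
\end{equation*}
The number of $j$ with $|\lambda_j(\xi)-E|\leq1$ is bounded uniformly, and for these $j$ we have $|1-E^d\lambda_j^{-d}|\leq C|\lambda_j-E|$. The product of the other factors of $F$ has modulus at most $\exp(E^d\sum_j\lambda_j^{-d})\leq C$. Thus $\sum_j\log^+|\lambda_j-E|^{-1}\leq C+\log^+|F|^{-1}$, and \eqref{EQ:logint} follows.

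Next we apply Lemma~\ref{LE:boundary} with $n=1$ and $\mathcal D_1=H_0^1(\Lambda_L)$. For $\mathcal D_2$ we take the restrictions to $\Lambda_L$ of the functions $e^{i\xi\cdot x}u$, where $u\in H^1_{\mathrm{loc}}(\R^d)$ is $L\Z^d$-periodic. Then $H_2$ is unitarily equivalent to the direct sum of $H_0(\xi+2\pi k/L)$ over $k\in\{0,\dots,L-1\}^d$. Averaging over $\xi$ we get
\begin{equation*}
 \nu_{B_0,L}(I_{e^{-s}})\leq\nu_{\mathrm{per}}(I_{C_0e^{-s}})+C_0s/L\qquad\text{for $s\geq1$}.
\end{equation*}
The left-hand side of \eqref{EQ:periodic} is at most $\int_0^T\nu_{B_0,L}(I_{e^{-s}})\,ds$. By \eqref{EQ:Weyl} and the last inequality, this is bounded by
\begin{equation*}
 C+\int\log^+\frac{C_0}{|\lambda-E|}\,d\nu_{\mathrm{per}}(\lambda)+\frac{C_0T^2}{2L}.
\end{equation*}
The integral is bounded uniformly for $E\in K$, by \eqref{EQ:logint} and the local finiteness of $\nu_{\mathrm{per}}$.
\end{proof}

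\section{Finite volume model problem}\label{sec:model}
\begin{thm}\label{THM:finite}
Let $H_\omega$ satisfy Assumption~\ref{ASS:main} and let $K\subset(0,\infty)$ be a compact set containing no eigenvalue of $H_0$. There are constants $C$ and $\eps_0>0$ such that
\begin{equation*}
 \E\,\nu_{B_\omega,L}(I_\eps)\leq C\log(L)\Big(\frac1{|\log\eps|}+\frac{|\log\eps|}L\Big)
\end{equation*}
for all $E\in K$, $\eps\in(0,\eps_0]$ and $L\geq2$.
\end{thm}
\begin{proof}
Put $T=|\log\eps|$ and $X(\omega)=\nu_{B_\omega,L}(I_\eps)$. The set $Q$ is compact, convex and contains $0$. After enlarging $m$, the family $t\mapsto B_{t\omega}$ is therefore an $m$-analytic path for every $\omega\in Q^{\Z^d}$, with $m$ independent of $\omega$. All these paths start at the periodic field $B_0$.

We take $p=d$ and $\phi(\lambda)=\min(G_d(\lambda,E),T)$. By Lemma~\ref{LE:kernel} this function satisfies the hypotheses of Proposition~\ref{PRO:path} with $l=1$. If $\eps_0$ is small, then $T\geq1$ and \eqref{EQ:kernel} shows that $\phi\geq T/2$ on $I_\eps$. Using the upper bounds of Lemma~\ref{LE:kernel} for $\lambda\geq2E$ and $\lambda<2E$ separately, we also get
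\begin{equation*}
 \phi(\lambda)\leq C\lambda^{-d}+\min\Big(\log^+\frac1{|\lambda-E|},T\Big)\qquad\text{for $\lambda>0$}.
\end{equation*}
By \eqref{EQ:Weyl} and Lemma~\ref{LE:periodic} it follows that $\int\phi\,d\nu_{B_0,L}\leq C(1+T^2/L)$. Let $\delta=L^{-d-1}$ and let $\sigma$ be the normalised Lebesgue measure on $[1-\delta,1]$. Proposition~\ref{PRO:path} and \eqref{EQ:M} give, for every $\omega$,
\begin{equation}\label{EQ:ray}
 \int X(t\omega)\,d\sigma(t)\leq\frac{C\log L}T\Big(1+\frac{T^2}L\Big).
\end{equation}

It remains to remove the average over $t$. The variable $t\omega_k$ has the density $\rho_t=t^{-N}\rho(\cdot/t)$. For smooth $\rho$ we have
\begin{equation*}
 \norm{\partial_t\rho_t}_{L^1}=t^{-1}\int|N\rho(s)+s\cdot\nabla\rho(s)|\,ds .
\end{equation*}
By mollification we conclude that $\norm{\rho_t-\rho}_{L^1}\leq C(1-t)$ for $t\in[\frac12,1]$, since $\rho$ has bounded variation and compact support. The function $X$ is bounded by \eqref{EQ:Weyl}, and it depends on at most $|\Gamma|L^d$ of the variables $\omega_k$. Replacing these one at a time, we find
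\begin{equation}\label{EQ:TV}
 \big|\E X(t\omega)-\E X(\omega)\big|\leq CL^d\delta=C/L\qquad\text{for $t\in[1-\delta,1]$}.
\end{equation}
Taking the expectation in \eqref{EQ:ray} and using \eqref{EQ:TV} proves the theorem.
\end{proof}

\section{Proof of Theorem~\ref{THM:main}}\label{sec:main}
\begin{proof}[Proof of Theorem~\ref{THM:main}]
By \eqref{EQ:Weyl} we may assume that $\eps$ is small and that $K\subset[\frac1{2m},\infty)$. Apply Lemma~\ref{LE:boundary} with $\mathcal D_1=H^1_0(\Omega)$ and $\mathcal D_2=H^1_0(\Omega\setminus\mathcal W)$. Then $H_2$ is a direct sum of $n^d$ Dirichlet operators in cubes of side $L$, and their spectra all have the same distribution. Hence
\begin{equation*}
 \E\,\nu_{B_\omega,nL}(I_{2\eps})\leq\E\,\nu_{B_\omega,L}(I_{2C_0\eps})+C_0\frac{|\log\eps|}L .
\end{equation*}
By vague convergence and Fatou's lemma, the lower limit of the left-hand side as $n\to\infty$ is at least $\nu(I_\eps)$. Theorem~\ref{THM:finite} now gives
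\begin{equation*}
 \nu(I_\eps)\leq C\log(L)\Big(\frac1{|\log\eps|}+\frac{|\log\eps|}L\Big)\qquad\text{for all $L\geq2$}.
\end{equation*}
The choice $L=\lceil|\log\eps|^2\rceil$ yields \eqref{EQ:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{COR:models}]
By Thomas's theorem, $-\Delta+V_0$ has no eigenvalues when $V_0$ is real, bounded and periodic, see \cite{Th} and \cite[Section XIII.16]{RS}. In case $a)$ the matrix $B_\omega$ is on each cell a polynomial in finitely many $\omega_k$. So Assumption~\ref{ASS:main} holds after a shift of the energy, and Theorem~\ref{THM:main} applies.

In case $b)$ the potential is not analytic in $\omega$, so we move the randomness into the other coefficients. Since $r<r'$, there are $\gamma<1$ and a real $\chi\in C_0^\infty((0,1)^d)$ such that $\chi=1$ on $\supp w$ and $r\sum_i|\partial_i\chi|\leq\gamma$. Such a $\chi$ is obtained by mollifying a piecewise linear function of the distance to the boundary of the cell. The map
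\begin{equation*}
 \Phi(x)=x+\sum_k\chi(x-k)\omega_k
\end{equation*}
differs from the identity by a contraction in the maximum norm, so it is a diffeomorphism of $\R^d$. It fixes the boundaries of the cells and maps each cell onto itself. On $k+\supp w$ it is the translation by $\omega_k$. On the cell $k+(0,1)^d$ its Jacobian determinant is $D=1+\omega_k\cdot\nabla\chi(\cdot-k)\geq1-\gamma$.

The unitary map $\psi\mapsto v=D^{1/2}\,\psi\circ\Phi$ preserves $H_0^1(\Lambda_L)$ and hence the density of states. It transforms the form of $H_\omega$ into
\begin{equation*}
 \int\Big|(\Phi')^{-T}\Big(\nabla v-\frac{\nabla D}{2D}v\Big)\Big|^2+\sum_kw(x-k)|v|^2\,dx .
\end{equation*}
On each cell the coefficients are polynomials in $\omega_k$ divided by powers of $D$. They are therefore bounded and holomorphic in a complex neighbourhood of $Q$, and Assumption~\ref{ASS:main} holds after a shift of the energy. At $\omega=0$ the operator is $-\Delta+\sum_kw(\cdot-k)$, which has no eigenvalues.
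\end{proof}

\begin{proof}[Proof of Proposition~\ref{PRO:Dyson}]
Let the $\omega_k$ be uniformly distributed on $Q=[-1,1]$ and let $W=\omega_k$ on $[k,k+1)$. The form
\begin{equation*}
 \int|u'-Wu|^2+|u|^2\,dx
\end{equation*}
has a positive coefficient matrix with determinant $1$ and trace at most $3$. It satisfies Assumption~\ref{ASS:main} with $H_0=1-\Delta$, and $\nu$ is supported in $[1,\infty)$.

Put $Y(x)=\int_0^xW$ and let $L$ be large and even. By the central limit theorem, the event that $Y(L/2)\geq\sqrt L$ and $Y(L)\leq0$ has probability at least some $c>0$ independent of $L$. On this event the function $u(x)=\min(1,x,L-x)e^{Y(x)}$ in $H^1_0(\Lambda_L)$ satisfies
\begin{equation*}
 \norm{u'-Wu}^2\leq2e^2\qquad\text{and}\qquad\norm u^2\geq e^{2\sqrt L-2}.
\end{equation*}
So the lowest Dirichlet eigenvalue is at most $1+2e^{4-2\sqrt L}$. From \eqref{EQ:superadd} we get $\nu([1,1+2e^{4-2\sqrt L}])\geq c/L$. For small $\eps$ the claim follows by taking $L=2\lceil|\log\eps|^2\rceil$.
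\end{proof}

\section{Proof of Theorem~\ref{THM:ergodic}}\label{sec:ergodic}
For a general ergodic field, the energy at which $\nu_t$ concentrates may move with $t$. A bound at a fixed energy is then not enough. We use Proposition~\ref{PRO:path} for pairs of eigenvalues instead, which controls all energies at once.

\begin{proof}[Proof of Theorem~\ref{THM:ergodic}]
Add a large constant $c\geq1$ to \eqref{EQ:path} and shift $\nu_t$ accordingly. The coefficient matrices $B_\omega(t)$ are polynomials in $t$, and they form $m$-analytic paths with $m$ independent of $\omega$. At $t=0$ the operator is $c-\Delta$, so
\begin{equation*}
 d\nu_0(\lambda)=c_d\,\boldsymbol1_{(c,\infty)}(\lambda)(\lambda-c)^{d/2-1}\,d\lambda .
\end{equation*}
By the min-max principle each Dirichlet eigenvalue changes by a factor of at most $1+C|t-t'|$ between $t$ and $t'$. Hence $t\mapsto\nu_t$ is vaguely continuous.

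Fix $\theta\in(0,1)$ and $p\in\N$ with $p(1-\theta)\geq d+1$, and let $\beta=\frac\pi{4p}$. For $T\in(0,\infty]$ define
\begin{equation*}
 \phi_T(\lambda,\mu)=\min\big(G_p(\lambda,\mu),T\big)^\theta\,\big(\re(\lambda\mu)^{-p}\big)^{1-\theta}\qquad\text{on $\Sigma_\beta^2$}.
\end{equation*}
The function $\re(\lambda\mu)^{-p}$ is positive and pluriharmonic on $\Sigma_\beta^2$. The map $(x,y)\mapsto x^\theta y^{1-\theta}$ is concave and increasing in each variable. By Lemma~\ref{LE:kernel} and Jensen's inequality, $\phi_T$ is therefore continuous and plurisuperharmonic for finite $T$. Put
\begin{equation*}
 \mathcal I_\theta(t)=\iint\phi_\infty\,d\nu_t\,d\nu_t\in[0,\infty].
\end{equation*}
This is a lower semicontinuous function of $t$.

We claim that $\mathcal I_\theta(0)<\infty$. For $\lambda,\mu\geq1$ the upper bound in \eqref{EQ:kernel} gives $G_p^\theta\leq1+G_p\leq C(\lambda\mu)^{1/4}|\lambda-\mu|^{-1/4}$. Thus
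\begin{equation*}
 \mathcal I_\theta(0)\leq C\int_c^\infty\!\!\int_c^\infty\frac{f(\lambda)f(\mu)}{|\lambda-\mu|^{1/4}}\,d\lambda\,d\mu,\qquad f(\lambda)=\lambda^{-d-3/4}(\lambda-c)^{d/2-1}.
\end{equation*}
The integral is finite, because $f\in L^1\cap L^{3/2}$ and $|\cdot|^{-1/4}\in L^3+L^\infty$.

Let $M(\sigma)<\infty$ and $T<\infty$. Proposition~\ref{PRO:path} with $l=2$ holds for every $\omega$, and $B(0)=B_\omega(0)$ is deterministic. Hence
\begin{equation}\label{EQ:pairs}
 \int\E\Big[\int\phi_T\,d\nu^{\otimes2}_{B_\omega(t),L}\Big]\,d\sigma(t)\leq CM(\sigma)\int\phi_T\,d\nu^{\otimes2}_{B(0),L},
\end{equation}
where $C$ is independent of $T$ and $L$. For positive arguments $\phi_T\leq T^\theta(\lambda\mu)^{-p(1-\theta)}$. By vague convergence and \eqref{EQ:Weyl}, the integral on the right of \eqref{EQ:pairs} tends to $\int\phi_T\,d\nu_0^{\otimes2}\leq\mathcal I_\theta(0)$ as $L\to\infty$. For each $t$, almost sure vague convergence and Fatou's lemma show that the lower limit of the expectation on the left is at least $\int\phi_T\,d\nu_t^{\otimes2}$. We apply Fatou's lemma in $t$ and then let $T\to\infty$. This gives
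\begin{equation}\label{EQ:energy}
 \int\mathcal I_\theta(t)\,d\sigma(t)\leq CM(\sigma)\,\mathcal I_\theta(0)<\infty .
\end{equation}

Let $Z$ be the Borel set of those $t$ for which $\mathcal I_\theta(t)=\infty$ for some rational $\theta\in(0,1)$. By \eqref{EQ:energy} we have $\sigma(Z)=0$ whenever $M(\sigma)<\infty$. If $Z$ had positive capacity, it would contain a compact set of positive capacity. By Frostman's theorem the equilibrium measure $\sigma$ of that set satisfies $\sup_z\int\log|t-z|^{-1}\,d\sigma(t)<\infty$, and hence $M(\sigma)<\infty$. Since $\sigma(Z)=1$, this is a contradiction. So $Z$ has capacity zero.

Finally let $t\notin Z$ and $\kappa<\frac12$, and choose a rational $\theta\in(0,1)$ with $\theta\geq2\kappa$. Let $E\leq E_0$ and $\eps<(2mp)^{-1}$. If $\lambda,\mu\in I_\eps\cap\supp\nu_t$, then $G_p(\lambda,\mu)\geq\log\frac1{2mp\eps}$ by \eqref{EQ:Weyl} and \eqref{EQ:kernel}. Moreover $(\lambda\mu)^{-p}$ is bounded below in terms of $E_0$ and $p$. Therefore
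\begin{equation*}
 \nu_t(I_\eps)^2\Big(\log\frac1{2mp\eps}\Big)^\theta\leq C\,\mathcal I_\theta(t)<\infty .
\end{equation*}
This is the stated bound for small $\eps$. For the remaining $\eps\leq\frac12$ it follows from \eqref{EQ:Weyl}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AK} M.~A. Akcoglu and U.~Krengel. Ergodic theorems for superadditive processes. \emph{J. Reine Angew. Math.} 323 (1981), 53--67.
\bibitem{Au} B.~Aupetit. \emph{A primer on spectral theory}. Springer, 1991.
\bibitem{Bo} J.~Bourgain. An approach to Wegner's estimate using subharmonicity. \emph{J. Stat. Phys.} 134 (2009), 969--978.
\bibitem{BK} J.~Bourgain and A.~Klein. Bounds on the density of states for Schr\"odinger operators. \emph{Invent. Math.} 194 (2013), 41--72.
\bibitem{CHK} J.-M. Combes, P.~D. Hislop and F.~Klopp. An optimal Wegner estimate and its application to the global continuity of the integrated density of states for random Schr\"odinger operators. \emph{Duke Math. J.} 140 (2007), 469--498.
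\bibitem{CS1} W.~Craig and B.~Simon. Subharmonicity of the Lyaponov index. \emph{Duke Math. J.} 50 (1983), 551--560.
\bibitem{CS2} W.~Craig and B.~Simon. Log H\"older continuity of the integrated density of states for stochastic Jacobi matrices. \emph{Comm. Math. Phys.} 90 (1983), 207--218.
\bibitem{DS} F.~Delyon and B.~Souillard. Remark on the continuity of the density of states of ergodic finite difference operators. \emph{Comm. Math. Phys.} 94 (1984), 289--291.
\bibitem{DV} A.~Dicke and I.~Veseli\'c. Unique continuation for the gradient of eigenfunctions and Wegner estimates for random divergence-type operators. \emph{J. Funct. Anal.} 285 (2023), 110040.
\bibitem{Dy} F.~J. Dyson. The dynamics of a disordered linear chain. \emph{Phys. Rev.} 92 (1953), 1331--1338.
\bibitem{EH} L.~Erd\H{o}s and D.~Hasler. Wegner estimate and Anderson localization for random magnetic fields. \emph{Comm. Math. Phys.} 309 (2012), 507--542.
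\bibitem{Fi} N.~Filonov. Second-order elliptic equation of divergence form having a compactly supported solution. \emph{J. Math. Sci.} 106 (2001), 3078--3086.
\bibitem{FH} X.~Fu and Z.~Huang. Absence of flat bands for generic periodic tensors. arXiv:2612.10563, 2026.
\bibitem{HK} P.~D. Hislop and F.~Klopp. The integrated density of states for some random operators with nonsign definite potentials. \emph{J. Funct. Anal.} 195 (2002), 12--47.
\bibitem{HKNSV} D.~Hundertmark, R.~Killip, S.~Nakamura, P.~Stollmann and I.~Veseli\'c. Bounds on the spectral shift function and the density of states. \emph{Comm. Math. Phys.} 262 (2006), 489--503.
\bibitem{Ka} T.~Kato. \emph{Perturbation theory for linear operators}. Springer, 1995.
\bibitem{KM} W.~Kirsch and F.~Martinelli. On the density of states of Schr\"odinger operators with a random potential. \emph{J. Phys. A} 15 (1982), 2139--2156.
\bibitem{Kl} F.~Klopp. Localization for some continuous random Schr\"odinger operators. \emph{Comm. Math. Phys.} 167 (1995), 553--569.
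\bibitem{KLNS} F.~Klopp, M.~Loss, S.~Nakamura and G.~Stolz. Localization for the random displacement model. \emph{Duke Math. J.} 161 (2012), 587--621.
\bibitem{Kr} H.~Kr\"uger. Localization for random operators with non-monotone potentials with exponentially decaying correlations. \emph{Ann. Henri Poincar\'e} 13 (2012), 543--598.
\bibitem{LPPV} D.~Lenz, N.~Peyerimhoff, O.~Post and I.~Veseli\'c. Continuity properties of the integrated density of states on manifolds. \emph{Jpn. J. Math.} 3 (2008), 121--161.
\bibitem{Ra} T.~Ransford. \emph{Potential theory in the complex plane}. Cambridge University Press, 1995.
\bibitem{RS} M.~Reed and B.~Simon. \emph{Methods of modern mathematical physics IV. Analysis of operators}. Academic Press, 1978.
\bibitem{Si} B.~Simon. Schr\"odinger operators in the twenty-first century. In \emph{Mathematical physics 2000}, 283--288. Imperial College Press, 2000.
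\bibitem{Th} L.~E. Thomas. Time dependent approach to scattering from impurities in a crystal. \emph{Comm. Math. Phys.} 33 (1973), 335--343.
\bibitem{Ve} I.~Veseli\'c. Wegner estimate and the density of states of some indefinite alloy-type Schr\"odinger operators. \emph{Lett. Math. Phys.} 59 (2002), 199--214.
\end{thebibliography}

\end{document}
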